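# Nonlinear Landau damping in ℝ³ for equilibria with power-law tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear asymptotic stability and scattering for the unscreened Vlasov–Poisson system on ℝ³ near homogeneous equilibria with tail $|v|^{-3-\alpha}$, for every $0<\alpha<9/4$. The equilibria need not be analytic or radial, and the perturbations need not be neutral. To our knowledge, this was previously known only for the Poisson equilibrium, which has $\alpha=1$.

## 1. Introduction

We study
$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int F\,dv-1 \tag{1.1}$$
on $\mathbb R^3_x\times\mathbb R^3_v$, with $F=\mu(v)+f$ and $f(0)=f_0$.

### Previous results

Ionescu, Pausader, Wang and Widmayer [6, Theorem 1.1] described the Green's function of the *linearized* problem for analytic radial equilibria whose one-dimensional marginals are $O(|r|^{-d})$, $d>1$. Other linear results are in [2, 3, 8, 12]. In particular, [8, 12] treat non-analytic radial equilibria.

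The *nonlinear* theorem [6, Theorem 1.2], proved in [7], concerns only the Poisson equilibrium $\pi^{-2}(1+|v|^2)^{-2}$. The authors of [6] state that they expect it to extend to more general equilibria. Q.-H. Nguyen, Wei and Zhang [11] gave a shorter proof for neutral data, and Ionescu and Q.-H. Nguyen [5] treated the two-dimensional Poisson equilibrium.

These proofs use the explicit response kernel $e^{-t|k|}\sin t$, in which plasma oscillations are damped as fast as phase mixing acts. Nonlinear theorems for general equilibria concern other settings: the torus [10], screened interactions [1, 4], and the Vlasov–Klein–Gordon system [13].

### The new result

Write $\langle z\rangle=1+|z|$. For $e\in S^2$, let $\mu_e(r)=\int_{v\cdot e=r}\mu$. We assume:

* **(H1)** $\mu$ is even, $\int\mu=1$, and $|\nabla^n\mu(v)|\lesssim_n\langle v\rangle^{-3-\alpha-n}$ for all $n\ge0$.
* **(H2)** $-\mu_e'(r)\gtrsim r\langle r\rangle^{-3-\alpha}$ for $r>0$, uniformly in $e$.

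For radial $\mu$ we have $\mu_e'(r)=-2\pi r\mu(re)$, so (H2) just says $\mu\gtrsim\langle v\rangle^{-3-\alpha}$. The hypotheses also hold for all anisotropic kappa distributions $c(1+v\cdot\mathsf Mv)^{-(3+\alpha)/2}$ with $\mathsf M$ positive definite. Set
$$\gamma=\max(1,\alpha),\qquad \sigma=\max(0,\alpha-2),\qquad \beta=\max(1,2/\gamma).$$

**Theorem 1.** *Let $0<\alpha<9/4$, assume (H1) and (H2), and let $\eta>0$ be small. There are $M_0$ and $\bar\varepsilon>0$ such that, if*
$$\varepsilon_0:=\max_{n\le M_0}\sup_{x,v}\langle (x,v)\rangle^{M_0}|\nabla_{x,v}^nf_0|\le\bar\varepsilon,$$
*then (1.1) has a global $C^1$ solution with the following properties.*

*(i) Let $E_{\rm L}$ be the explicit linear Langmuir field defined after (3.5). Then*
$$\|E_{\rm L}(t)\|_\infty\lesssim\varepsilon_0\langle t\rangle^{-\beta+\eta},\qquad \|E(t)-E_{\rm L}(t)\|_\infty\lesssim\varepsilon_0\langle t\rangle^{-\beta-\frac{1-4\sigma}{\gamma}+\eta}.$$

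*(ii) The solution scatters to free transport: for some $f_\infty$,*
$$\sup_x\int|f(t,x+tv,v)-f_\infty(x,v)|\,dv\lesssim\varepsilon_0\langle t\rangle^{-1+\frac{3\sigma}{2\gamma}+\eta}.$$
*If $\alpha<2$, then also $\sup_{x,v}|f(t,x+tv,v)-f_\infty(x,v)|\lesssim\varepsilon_0\langle t\rangle^{1-\beta+\eta}$.*

*(iii) It is unique among $C^1$ solutions with $\langle v\rangle^{(5+\alpha)/2}f\in L^\infty_{t,\rm loc}L^2$ and $E\in L^\infty_{t,\rm loc}(L^2\cap W^{1,\infty})$.*

In the notation of [6], $d=\alpha+1$. Theorem 1 therefore passes from the linear theory of [6] to nonlinear stability for the family $m_0=c_d(1+r^2)^{-d/2}$ with $1<d<13/4$, where only $d=2$ was known.

* It covers the whole fat-tail range $1<d\le3$.
* For $\alpha>1$, the damping rate $|k|^\alpha$ of plasma oscillations is much smaller than the phase-mixing rate $|k|$.
* For $\alpha>2$, the equilibrium is thin-tailed in the sense of [6]: it has finite temperature, and the oscillations disperse.

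We do not treat $\alpha\ge9/4$ or Maxwellians, and we do not claim that $9/4$ is a true threshold. We also require more derivatives of $f_0$ than [7, 11].

### Method

We write $E=\partial_tA+R$, with the oscillations carried by $A$, and pass to the canonical momentum $p=v-A$. This exact change of gauge replaces the integrations by parts in time of [7]. We then estimate the derivative of the velocity moments with respect to the field in $L^1_x$, and sum over frequencies by Meyer's telescoping argument [9]. Straightening the characteristics is an idea from [4]. The use of the first three moments comes from [11].

### Notation

Fix $\delta=\min(\alpha,1-4\sigma,\eta)/100$ and put
$$\lambda(t)=\langle t\rangle^{1/\gamma},\qquad \ell(t)=\log(2+t),\qquad a=\tfrac32\sigma+\delta,\qquad \mathsf n(t)=\langle t\rangle^{-1+10\delta}\lambda(t)^{4\sigma}.$$
Then $a<1/2$, and for $s\le t$,
$$\lambda(s)^{-2}\le\langle s\rangle^{-1}\lambda(t)^\sigma,\qquad \mathsf n(t)\le\lambda(t)\langle t\rangle^{-1}. \tag{1.2}$$
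The second inequality is where $\alpha<9/4$ is needed.

The letters $K,L$ denote dyadic numbers, and $J,V$ dyadic numbers $\ge1$. We write $u_K=\Pi_Ku$ for the Littlewood–Paley projection to $|k|\sim K$, and $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$. A tilde denotes the Fourier transform in $x$ and Laplace transform in $t$. Constants may depend on $\mu$ and $\delta$.

## 2. The linear kernels

For $\operatorname{Re}\zeta\ge0$ and $k\ne0$, let
$$\mathcal K(\zeta,k)=\int_0^\infty t\hat\mu(tk)e^{-\zeta t}dt,\qquad \mathcal P=(\zeta+|k|)^2(1+\mathcal K).$$
Let $Q(k)=3\int(k\cdot v)^2\mu\,dv$ if $\alpha>2$, and $Q(k)=|k|^2$ otherwise. This form is positive definite. Put $\Omega=\sqrt{1+Q}$. We write $g=O_*(w)$ if
$$|\partial_\zeta^n\nabla_k^jg|\lesssim_{n,j}w\,(|\zeta|+|k|)^{-n}|k|^{-j}\quad\text{for all }n,j.$$

**Lemma 2.**

*(a) $\mathcal K=O_*((|\zeta|+|k|)^{-2})$. For $\frac12\le|\zeta|\le2$ and $|k|\le\frac12$,*
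$$\mathcal K=\zeta^{-2}-Q\zeta^{-4}+O_*\big(|k|^\alpha\log(1/|k|)\big).$$

*(b) $\mathcal P\neq0$. Outside any fixed neighbourhood of the points $(\pm i,0)$, we have $|\mathcal P|\gtrsim(1+|\zeta|+|k|)^2$.*

*(c) If $|\zeta\mp i|\le\frac13$, $|k|\le1$ and $\operatorname{Re}\zeta>0$, then $|1+\mathcal K|\gtrsim\operatorname{Re}\zeta+|k|^\alpha$.*

*Proof.* (a) Write $\mu=\sum_VV^{-3-\alpha}\phi_V(v/V)$, with $\phi_V$ even and bounded in $C_c^\infty$. Then $\mathcal K=\sum_VV^{-\alpha}\mathcal K_V(\zeta,Vk)$, where
$$\mathcal K_V(\zeta,\xi)=\int_0^\infty t\hat\phi_V(t\xi)e^{-\zeta t}dt=\int\frac{\phi_V(v)\,dv}{(\zeta+i\xi\cdot v)^2}.$$
These functions are even in $\xi$ and homogeneous of degree $-2$. They are smooth away from $(0,0)$, uniformly in $V$: use the first formula for $|\xi|\gtrsim|\zeta|$ and the second for $|\xi|\ll|\zeta|$. This gives the first claim.

For $|\zeta|\sim1$, subtract from $\mathcal K_V$ its Taylor polynomial in $\xi$ of degree $j$, with $j=0$ if $\alpha\le2$ and $j=2$ otherwise. The remainder at $\xi=Vk$ is $O_*(\min(|Vk|^{j+2},|Vk|^j))$. Summing against $V^{-\alpha}$ gives the expansion. For $\alpha\le2$, the term $Q\zeta^{-4}$ is within the error.

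(b) This is Penrose's argument [14]. With $e=k/|k|$, integration by parts gives
$$\zeta\mathcal K=\int_{\mathbb R}\frac{-r\mu_e'(r)}{\zeta+i|k|r}\,dr,\qquad \mathcal K(0,k)=|k|^{-2}\int_{\mathbb R}\frac{-\mu_e'(r)}r\,dr>0. \tag{2.1}$$
By (H2), $\operatorname{Re}(\zeta\mathcal K)>0$ for $\zeta\ne0$, including on the imaginary axis. Hence $\mathcal K\notin(-\infty,0]$, and $\mathcal P\ne0$.

The function $H=(\zeta+|k|)^2\mathcal K$ is homogeneous of degree $0$. It is continuous and nonzero away from $(0,0)$, with $H(\zeta,0)=1$. Thus $|H|\sim1$, and $\mathcal P=(\zeta+|k|)^2+H$ obeys the lower bound near $(0,0)$ and near infinity. Compactness handles the rest, since $\mathcal P(\zeta,0)=\zeta^2+1$.

(c) Take the real part in (2.1) and keep only the interval $\big||k|r+\operatorname{Im}\zeta\big|\le\operatorname{Re}\zeta$. There $-r\mu_e'(r)\gtrsim|k|^{1+\alpha}$. Hence $\operatorname{Re}(\zeta+\zeta\mathcal K)\gtrsim\operatorname{Re}\zeta+|k|^\alpha$. ∎

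Define
$$\Xi=\frac{|k|(\zeta^2+\Omega^2)}{(\zeta+|k|)(\zeta+\Omega)^2},\qquad\text{so that}\qquad \frac{1-\Xi}{\zeta}=\frac1{\zeta+|k|}\Big(1+\frac{2|k|\Omega}{(\zeta+\Omega)^2}\Big).$$
Let $G_E,G_A,G_R$ be the causal kernels with transforms $1/\mathcal P$, $(1-\Xi)/(\zeta\mathcal P)$ and $\Xi/\mathcal P$. They vanish at $t=0$, and $G_E=\partial_tG_A+G_R$.

**Proposition 3.** *Let $l\in\{0,1\}$, $M\ge0$ and $D=\langle K^2t\rangle$. Then*
$$|\partial_t^lG_{E,K}|+\langle K\rangle|\partial_t^lG_{A,K}|+\frac{\langle K\rangle\langle Kt\rangle}K|\partial_t^lG_{R,K}|\lesssim_M\begin{cases}\ell^{C_M}K^3D^{-3/2}\langle Kx/D\rangle^{-4}\langle K^\gamma t\rangle^{-M},&K\le1,\\ K^{2+l}\langle Kx\rangle^{-4}\langle Kt\rangle^{-M},&K>1.\end{cases}$$

*Proof.* We invert on the line $\operatorname{Re}\zeta=1/(10\langle t\rangle)$. The symbol $(\zeta+\Omega)^{-1}$ has inverse Laplace transform $e^{-t\Omega}$, which obeys the bound claimed for $\partial_tG_E$. It therefore suffices to treat
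$$\frac{\zeta^l}{\mathcal P}-\frac l{\zeta+\Omega},\qquad \langle K\rangle\frac{\zeta^{l-1}(1-\Xi)}{\mathcal P},\qquad \frac{\langle K\rangle}K\frac{\zeta^l\Xi}{\mathcal P}. \tag{2.2}$$
When $K$ is below a small constant, we split off two resonant parts using cutoffs $\chi(\operatorname{Im}\zeta\mp\Omega(k))$. Here $\chi=1$ near $0$ and is supported in $[-\frac1{10},\frac1{10}]$.

*Nonresonant part.* By Lemma 2(a,b), each symbol in (2.2) is
$$O_*\big(\langle K\rangle^l(|\zeta|+K)^{-1}(1+|\zeta|+K)^{-1}\big).$$
Integration by parts in $\operatorname{Im}\zeta$ and $k$ gives the stated bound for $K>1$. For $K\le1$ it gives $\ell K^3\langle Kx\rangle^{-4}\langle Kt\rangle^{-M'}$ for every $M'$, which is stronger than required.

*Resonant parts.* Put $\zeta=\pm i\Omega(k)+z$, and take $k$-derivatives at fixed $z$. At $z=0$ we have $1+\zeta^{-2}-Q\zeta^{-4}=Q^2\Omega^{-4}$. So Lemma 2(a) gives
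$$1+\mathcal K=z\,c(z,k)+e(z,k),\qquad |\partial_z^n\nabla_k^je|\lesssim K^{\alpha-j}\log(1/K),$$
with $c$ smooth and $|c|\sim1$.

Let $d=|z|+K^\alpha$. We have $K^\alpha\log(1/K)\lesssim\ell\,(\langle t\rangle^{-1}+K^\alpha)$, so Lemma 2(c) implies $|e|\lesssim\ell|1+\mathcal K|$. Hence
$$|1+\mathcal K|\gtrsim d/\ell,\qquad |\partial_z^n\nabla_k^j(1+\mathcal K)|\lesssim\ell K^{-j}d^{1-n}.$$
The derivatives $\partial_z^n\nabla_k^j$ of the first two symbols in (2.2) are therefore $O(\ell^CK^{-j}d^{-1-n})$. For the third they are $O(\ell^CK^{-j}d^{-n})$, because $\zeta^2+\Omega^2=z(z\pm2i\Omega)$.

After integration by parts in $\operatorname{Im}z$, each inverse Laplace transform has the form $e^{\pm it\Omega(k)}b(t,k)$, with
$$|\nabla_k^jb|\lesssim\ell^CK^{-j}\langle K^\alpha t\rangle^{-M}.$$
For the third symbol there is an extra factor $\langle t\rangle^{-1}$.

Finally, rescale $k=K\xi$. The phases $(\Omega(K\xi)-1)/K^2$ are bounded in $C^\infty$ and have uniformly positive Hessians. Stationary phase for $|Kx|\lesssim D$, and integration by parts for $|Kx|\gg D$, give the factor $K^3D^{-3/2}\langle Kx/D\rangle^{-4}$. Since $K^\alpha\ge K^\gamma$, this completes the proof. ∎

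## 3. The fields generated by a source

For $u=\sum_Ku_K$, put $[u]_t=\sup_KK\langle\lambda(t)K\rangle^{10}\|u_K\|_1$. Bernstein's inequality gives
$$\sum_K\|u_K\|_\infty\lesssim\lambda^{-2}[u]_t,\qquad \|u\|_2\lesssim[u]_t,\qquad [uw]_t\lesssim\lambda^{-2}[u]_t[w]_t. \tag{3.1}$$
For the product bound, put the factor of higher frequency, which is $\gtrsim K$, in $L^1$. The same proof works with an extra weight $\langle K\rangle$ in the norm.

Let $I_t$ be the interval $[2^n-1,2^{n+1}-1)$ containing $t$. Call a Lipschitz curve $Y$ on $I_t$ *almost straight* if $|\dot Y-v|\le|v|/2$ for some fixed $v$.

For a pair $U=(A,B)=\sum_KU_K$ of time-dependent gradient fields, let $\|U\|$ be the least $\varepsilon$ such that
$$K\|A_K(t)\|_1+\|B_K(t)\|_1\le\varepsilon\lambda^a\langle\lambda K\rangle^{-10}\langle K\rangle^{-1}, \tag{3.2}$$
$$\|A_K(t)\|_\infty+\langle t\rangle\|B_K(t)\|_\infty+K\int_{I_t}|\dot Y||A_K(\tau,Y)|\,d\tau\le\varepsilon\lambda^{-2+\delta}\,\lambda K\langle\lambda K\rangle^{-6} \tag{3.3}$$
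for all $t$, all $K$ and all almost straight $Y$. These bounds are translation invariant. So each $x$-derivative of $U_K$ costs $CK$, and $\|\sum_Kc_K(t)U_K\|\lesssim\|U\|$ whenever $|c_K(t)|\le1$.

Let $E_0=\nabla\Delta^{-1}\int f_0\,dv$ and $j_0=\int vf_0\,dv$. Suppose that $\mathcal N$ is a gradient field with
$$\|\mathcal N_K(t)\|_1\le\varepsilon\lambda\langle t\rangle^{-1}\langle\lambda K\rangle^{-10}\quad\text{for a.e. }t. \tag{3.4}$$
Define
$$E=(\partial_t+2|\nabla|)G_E*_xE_0-G_E*_x\mathbb Qj_0+G_E*_{t,x}\mathcal N. \tag{3.5}$$
The sum of the first two terms is $E_{\rm L}$. Define $A$ and $R$ by the same formula with $G_A$ and $G_R$, and set $B=\frac12\nabla|A|^2-R$.

**Lemma 4.** *Let $\varepsilon_0\le\varepsilon\le1$. The fields $E,A,R$ and their first two $x$-derivatives are continuous. Moreover $E=\partial_tA+R$, $A(0)=0$, and*
$$[E(t)]_t\lesssim\varepsilon\lambda^a,\qquad \|(A,B)\|\lesssim\varepsilon.$$

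*Proof.* The projections of $E_0$, $|\nabla|E_0$ and $\mathbb Qj_0$ have $L^1$ norm $\lesssim\varepsilon K^{-1}\langle K\rangle^{-20}$.

Let $K\le1$. For $s\le t$ we have
$$\langle\lambda(t)K\rangle\lesssim\langle\lambda(s)K\rangle\langle K^\gamma(t-s)\rangle,\qquad \langle K^2(t-s)\rangle\lesssim\lambda(t)^\sigma\langle K^\gamma(t-s)\rangle.$$
Splitting the integrals at $t/2$ gives
$$\int_0^t\frac{\lambda(s)\,ds}{\langle s\rangle\langle K^\gamma(t-s)\rangle^2}\lesssim\frac{\lambda}{\langle\lambda K\rangle},\qquad \int_0^t\frac{\lambda(s)\,ds}{\langle s\rangle\langle t-s\rangle}\lesssim\frac{\ell\lambda}{\langle t\rangle}. \tag{3.6}$$
The function $K^3D^{-3/2}\langle Kx/D\rangle^{-4}$ has $L^1$ norm $CD^{3/2}$. Proposition 3 therefore yields
$$K\|E_K\|_1+K\|A_K\|_1+\|R_K\|_1\lesssim\varepsilon\ell^C\lambda^{3\sigma/2}\langle\lambda K\rangle^{-10}.$$
For $K>1$ it yields
$$\|E_K\|_1+K\|A_K\|_1+\|R_K\|_1\lesssim\varepsilon K^{-2}\lambda\langle t\rangle^{-1}\langle\lambda K\rangle^{-10}. \tag{3.7}$$
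Together with (3.1), these prove (3.2) and the bound on $E$.

Next, $D^{-3/2}\langle Kx/D\rangle^{-4}\lesssim\langle Kx\rangle^{-3/2}$ uniformly in $D$. Thus, for every $K$ and all $\tau\in I_t$,
$$|A_K(\tau,\cdot)|\le\ell^C\langle\lambda K\rangle^{-10}K^3\langle K\cdot\rangle^{-3/2}*\nu,$$
where $\nu$ is independent of $\tau$ and $\|\nu\|_1\lesssim\varepsilon(\lambda+K^{-1})$. On an almost straight curve, $\int|\dot Y|\langle K(Y-y)\rangle^{-3/2}d\tau\lesssim K^{-1}$.

For $R$, use $K/\langle Kt\rangle\le\langle t\rangle^{-1}$ and the second bound in (3.6) if $K\le1$. Use (3.7) and Bernstein's inequality if $K>1$. Altogether, the left side of (3.3) for the pair $(A,R)$ is
$$\lesssim\varepsilon\ell^C(K^3\lambda+K^2)\langle\lambda K\rangle^{-10}\lesssim\varepsilon\lambda^{-2+\delta}(\lambda K)^2\langle\lambda K\rangle^{-9}.$$
It follows that $\|\Pi_K\nabla|A|^2\|_\infty\lesssim\varepsilon^2K\lambda^{-4+2\delta}\langle\lambda K\rangle^{-7}$. Since $\langle t\rangle\le\lambda^{3-\delta}$, this proves (3.3).

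Continuity follows from uniform convergence of the dyadic sums. The identity $\zeta\tilde A=\tilde E-\tilde R$ gives $A=\int_0^t(E-R)\,ds$. ∎

## 4. Trajectories

In Sections 4 and 5, $U=(A,B)$ is any pair with $\|U\|\lesssim\varepsilon$, where $\varepsilon_0\le\varepsilon\ll1$. Let $h=p\cdot A+\psi$, where $\nabla\psi=B$. The Hamiltonian $|p|^2/2+h$ generates the volume-preserving flow
$$\dot X=P+A(\tau,X),\qquad \dot P=-\nabla_xh(\tau,X,P),\qquad (X,P)(s)=(y,q).$$
We call $U$ *$J$-limited* if $U(\tau)$ has spectrum in $\{|k|\le CJ/\lambda(\tau)\}$ for every $\tau$.

**Lemma 5.** *Let $c=3-\gamma-\delta>0$. Along every trajectory, for $1\le n\le3$,*
$$\int_{I_t}\big(\langle\tau\rangle\lambda^{n-2}|\nabla_x^nh|+\lambda^{n-1}|\nabla^nA|\big)\,d\tau\lesssim\varepsilon\lambda(t)^{-c}. \tag{4.1}$$
*If $U$ is $J$-limited, this holds for every $n\ge2$ with an extra factor $J^{n-2}$ on the right.*

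*Proof.* The sup bounds in (3.3) handle everything except $|P||\nabla^nA|$. By Gronwall's inequality, they also give
$$|P-P_0|+|\dot X-P_0|\lesssim\varepsilon\big(|P_0|+\lambda/\langle t\rangle\big)\quad\text{on }I_t,$$
where $P_0=P(\min I_t)$.

If $|P_0|\le\lambda/\langle t\rangle$, then $\int_{I_t}|P|\lesssim\lambda$, and we use the sup bound on $A$. Otherwise $X$ is almost straight and $|P|\sim|\dot X|$, and we use the integral bound in (3.3). In both cases $\int_{I_t}|P||\nabla^nA|\lesssim\varepsilon\lambda^{-1-n+\delta}$.

In the $J$-limited case, the dyadic sums stop at $\lambda K\sim J$. ∎

**Lemma 6.** *Write $r=|\tau-s|$ and $\lambda=\lambda(\tau)$, and evaluate $X,P$ at time $\tau$.*

*(a) $|P-q|\lesssim\varepsilon$, and $|X-y-(\tau-s)q|+|\partial_qX-(\tau-s)\mathrm{Id}|\lesssim\varepsilon r$.*

*(b) For $n=1,2$: $|\partial_q^nX|\lesssim\lambda(r/\lambda)^n$ and $|\partial_q^nP|\lesssim(r/\lambda)^{n-1}(1+r/\langle\tau\rangle)$.*

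*(c) For $\tau\ge s$: $|\partial_q^2X|\lesssim r\lambda^{2\sigma+\delta}$.*

*(d) For $\tau\le s$:*
$$|\partial_yX|\lesssim1,\quad |\partial_yP|\lesssim\langle\tau\rangle^{-1},\quad |\partial_y\partial_qX|\lesssim r/\lambda,\quad |\partial_y\partial_qP|\lesssim\lambda^{-1}(1+r/\lambda).$$

*(e) Let $U$ be $J$-limited, $s=0$, $\tau\le t$ and $\Lambda=J\langle t\rangle/\lambda(t)$. Then $(\partial_y+\partial_q)X=\langle\tau\rangle(\mathrm{Id}+O(\varepsilon))$, and for $n\ge1$,*
$$\langle\tau\rangle^{-1}|\partial_{y,q}^nX|+|\partial_{y,q}^nP|\lesssim_n\Lambda^{n-1}.$$

*Proof.* The bounds without derivatives follow from (4.1) and $|A|\lesssim\varepsilon$. Any derivative $(\xi,\pi)$ of $(X,P)$ solves
$$\dot\xi=\pi+\nabla A\,\xi+\phi_1,\qquad \dot\pi=-\nabla_x^2h\,\xi-\nabla A\,\pi+\phi_2,$$
where $\phi_1,\phi_2$ involve only lower derivatives.

Below, integrals run over $\tau'$ between $s$ and $\tau$, and $r'=|\tau'-s|$. Since $\int|\nabla A|\lesssim\varepsilon$, Gronwall's inequality gives
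$$|\pi(\tau)|\lesssim|\pi(s)|+\int\big(|\phi_2|+|\nabla_x^2h||\xi|\big), \tag{4.2}$$
$$|\xi(\tau)|\lesssim|\xi(s)|+r|\pi(s)|+\int\big(|\phi_1|+|\tau-\tau'||\phi_2|\big)+\int|\tau-\tau'||\nabla_x^2h||\xi|. \tag{4.3}$$
We have $\int\langle\tau'\rangle|\nabla_x^2h|\lesssim\varepsilon$. So, when proving $|\xi|\lesssim\Phi$, the last term of (4.3) can be absorbed provided that
$$|\tau-\tau'|\Phi(\tau')\le\langle\tau'\rangle\Phi(\tau).$$
Now $|\tau-\tau'|r'\le\langle\tau'\rangle r$, and both $r/\lambda$ and $r/\langle\tau\rangle$ increase as $\tau$ moves away from $s$. The condition therefore holds for:

* $\Phi=r$ and $\Phi=r^2/\lambda$, in both time directions;
* $\Phi=1$ and $\Phi=r/\lambda$, when $\tau\le s$;
* $\Phi=\langle\tau\rangle$ and $\Phi=r\lambda^{2\sigma+\delta}$, when $\tau\ge s$.

For first derivatives $\phi_1=\phi_2=0$, and the stated upper bounds follow. Applying (4.3) to the difference from the free solution gives the two $O(\varepsilon)$ statements.

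For $\partial_q^2$ we have
$$|\phi_1|\lesssim r'^2|\nabla^2A|,\qquad |\phi_2|\lesssim r'^2|\nabla_x^3h|+r'(1+r'/\langle\tau'\rangle)|\nabla^2A|.$$
Their contribution to (4.3) is at most $Cr\int r'(\langle\tau'\rangle|\nabla_x^3h|+|\nabla^2A|)$. By (4.1) this is $O(r^2/\lambda)$. For $\tau\ge s$ it is also $O(r\lambda^{2\sigma+\delta})$, because $r'\le\tau'$ and $\gamma-1-c\le2\sigma+\delta$. Now (4.2) completes (b) and (c).

For $\partial_y\partial_q$ with $\tau\le s$, the bounds on $\phi_1,\phi_2$ have one factor $r'$ fewer. Since $|\tau-\tau'|\le\min(r,\tau')$, their contribution to (4.3) is $O(r/\lambda)$. With (4.2), this gives (d).

For (e), use induction on $n$. The chain rule gives
$$\frac{|\phi_1|}{\langle\tau'\rangle}+|\phi_2|\lesssim\sum_{i=2}^n\Lambda^{n-i}\big(\langle\tau'\rangle^i|\nabla_x^{i+1}h|+\langle\tau'\rangle^{i-1}|\nabla^iA|\big).$$
By Lemma 5 and $J\langle\tau'\rangle/\lambda(\tau')\le\Lambda$, the integral of this expression is $O(\Lambda^{n-1})$. Apply (4.3) and (4.2). ∎

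## 5. Velocity moments

Let $\mathcal F[U]$ be $F_0=\mu+f_0$ transported by the flow of Section 4. By Lemma 6(a), $|\mathcal F-\mu|\lesssim\varepsilon\langle p\rangle^{-4-\alpha}$. For $m\in C_c^\infty$, define the linear response and the remainder by
$$\mathcal L_m[U]=\int_0^t\!\!\int m(p)\,\nabla_xh(s,x-(t-s)p,p)\cdot\nabla\mu(p)\,dp\,ds,$$
$$\Sigma_m[U]=\int m(\mathcal F-\mu)\,dp-\mathcal L_m[U].$$
Both are continuous and vanish as $|x|\to\infty$.

Call a pair $U^\sharp=(A^\sharp,B^\sharp)$ of gradient fields *$L$-normalized* if it has spectrum in $|k|\sim L$ and
$$L\|A^\sharp(s)\|_1+\|B^\sharp(s)\|_1\le\lambda(s)^a.$$
Let $h^\sharp$ be its Hamiltonian, and put $\mathcal Z=\nabla_xh^\sharp\cdot\nabla_p-A^\sharp\cdot\nabla_x$. The derivative of $\mathcal F$ in the direction $U^\sharp$ solves the transport equation of the flow with source $\mathcal Z\mathcal F$ and zero data. Let $d\Sigma_m[U]U^\sharp$ be the corresponding derivative of $\Sigma_m$.

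We use two elementary inequalities. If $\theta\in C_c^1$, then $\int\nabla\theta=0$, and hence
$$\|\Pi_\kappa\nabla\theta\|_1\lesssim\kappa^\delta\|\langle\cdot\rangle^\delta\nabla\theta\|_1\quad\text{for all }\kappa>0. \tag{5.1}$$
If $g$ has spectrum in $|k|\lesssim K$ and $0\le b\le3$, Hölder's and Bernstein's inequalities give
$$\int\langle q\rangle^{-b-\delta}|g(y+rq)|\,dq\lesssim r^{b-3}\|g\|_{3/(3-b)}\lesssim r^{b-3}K^b\|g\|_1. \tag{5.2}$$

The next proposition is the main estimate.

**Proposition 7.** *Let $m\in C_c^\infty$ satisfy $|\nabla^nm|\lesssim\langle p\rangle^{2+\delta-n}$ for $n\le2$, and let $U^\sharp$ be $L$-normalized. Then, uniformly in the support of $m$,*
$$K\|\Pi_K\,d\Sigma_m[U]U^\sharp(t)\|_1\lesssim\varepsilon(KL)^\delta\langle t\rangle^{-1+7\delta}\lambda(t)^{4\sigma}.$$

*Proof.* **Step 1: representation.** Fix $s<t$ and $y$, and write $X(t)=y+(t-s)W(q)$. By Lemma 6(a), $W$ is a diffeomorphism that is $C^1$-close to the identity. Set
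$$\Theta(q)=m(P(t))\,\mathcal Z\mathcal F(s,y,q),\qquad \Theta_0(q)=m(q)\,\mathcal Z\mu(s,y,q),$$
$$\Upsilon=\frac{\Theta}{\det\nabla W}\circ W^{-1}-\Theta_0.$$
By Duhamel's formula and Liouville's theorem,
$$d\Sigma_m[U]U^\sharp(t,x)=\int_0^t\!\!\int(t-s)^{-3}\,\Upsilon\Big(\frac{x-y}{t-s}\Big)\,dy\,ds.$$
By (5.1), the quantity to be estimated is at most $CK^\delta\int_0^t(t-s)^{-1+\delta}\mathcal I(s)\,ds$, where
$$\mathcal I(s)=\iint\langle q\rangle^\delta|(\nabla\Upsilon)(W(q))|\,dq\,dy.$$
We shall prove
$$\mathcal I(s)\lesssim\varepsilon L^\delta\lambda(s)^a\cdot\langle s\rangle^{-1}\langle t\rangle^{3\delta}\lambda(t)^{\sigma+a}. \tag{5.3}$$
This suffices, because $\sigma+2a=4\sigma+2\delta$ and $\int_0^t(t-s)^{-1+\delta}\langle s\rangle^{-1}ds\lesssim\langle t\rangle^{-1+2\delta}$.

**Step 2: averaging over trajectories.** In the rest of this proof, $r=|\tau-s|$, and $\lambda$ without an argument means $\lambda(\tau)$. Put
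$$u=(|\nabla A^\sharp|+|B^\sharp|)(s,y),\qquad u'=|A^\sharp(s,y)|,\qquad \omega=\langle q\rangle^{-1}+r/\lambda,\qquad \mathsf w=\langle q\rangle^{2\delta-\alpha},$$
$$g=\sum_{n=0}^2\lambda^n\big(|\nabla^{n+1}A|+|\nabla^nB|\big)(\tau,X(\tau)),\qquad \mathcal Y(\tau)=\Big(u\,\omega^2+\frac{u'\omega}{\lambda\langle q\rangle}\Big)g.$$

By Lemma 6(a), $q\mapsto X(\tau)$ is a diffeomorphism with Jacobian $\sim r^3$, and $\langle q\rangle\sim\langle(X-y)/r\rangle$. Let $g_1,g_2$ have frequencies $\sim L$ and $\sim L'$. Change variables from $q$ to $X(\tau)$ and apply (5.2) to the function of lower frequency. This gives
$$\iint\langle q\rangle^{-b-\delta}|g_1(y)||g_2(X(\tau))|\,dq\,dy\lesssim r^{b-3}\min(L,L')^b\|g_1\|_1\|g_2\|_1. \tag{5.4}$$

Now $\mathcal Y$ is bounded by the terms
$$u\,(r/\lambda)^i\langle q\rangle^{i-2}g\quad(i=0,2),\qquad u'\lambda^{-1}(r/\lambda)^i\langle q\rangle^{i-2}g\quad(i=0,1).$$
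Apply (5.4) with $b=2-i+2\delta$, which is allowed since $5\delta\le\alpha$. Bound $\min(L,L')^b$ by $L^\delta L'^{\,b-\delta}$ for $u$, and by $L^{1+\delta}L'^{\,b-1-\delta}$ for $u'$.

By (3.2), the pieces of $g$ at frequency $L'$ have $L^1$ norm $\lesssim\varepsilon\lambda^a\langle\lambda L'\rangle^{-8}$. All the powers of $L'$ above lie in $(0,3)$, so summing over $L'$ gives
$$\iint\mathsf w\,\mathcal Y(\tau)\,dq\,dy\lesssim\varepsilon L^\delta\lambda(s)^a\,r^{-1+2\delta}\lambda^{a-2}. \tag{5.5}$$

**Step 3: pointwise bounds.** We claim that $\langle q\rangle^\delta|(\nabla\Upsilon)(W)|\lesssim T_1+\dots+T_5$. Here, with $s'=s/2$ for $s\ge1$ and $s'=0$ otherwise,
$$T_1=\mathsf w\int_0^t\mathcal Y\,d\tau,\qquad T_2=\frac{\mathsf w}{\langle s\rangle}\int_s^t\langle\tau\rangle\mathcal Y\,d\tau,\qquad T_3=\lambda(t)^{2\sigma+\delta}\,\mathsf w\int_0^{s'}\frac\lambda r\,\mathcal Y\,d\tau,$$
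$$T_4=\frac{\mathsf w\,u}{\langle q\rangle^3(t-s)}\int_s^t|A(\tau,X)|\,d\tau,\qquad T_5=\varepsilon\,\frac{(\langle s\rangle+\lambda(t)^{2\sigma+\delta})(\langle s\rangle u+u')}{\langle X(0)\rangle^8\langle q\rangle^8}.$$
Since $|\nabla^n\Theta_0|\lesssim u\langle q\rangle^{-1-\alpha+\delta-n}$ for $n\le2$, differentiating $\Upsilon$ gives
$$|(\nabla\Upsilon)(W)|\lesssim|\nabla(\Theta-\Theta_0)|+|\Theta||\nabla^2W|+u\langle q\rangle^{-2-\alpha+\delta}\Big(|\nabla W-\mathrm{Id}|+\frac{|W-q|}{\langle q\rangle}\Big). \tag{5.6}$$

*Times after $s$.* Lemma 6(b) gives $|\partial_q^nX|\lesssim\lambda\omega^n$ and $|\partial_q^nP|\lesssim\langle q\rangle\omega^n$ for $n=1,2$. By the chain rule,
$$|\partial_q^n[\nabla_xh(\tau,X,P)]|\lesssim\langle q\rangle\omega^ng\quad(n\le2),\qquad |\partial_q^n[A(\tau,X)]|\lesssim r\omega^{n-1}g\quad(n=1,2).$$
Integrate the equations of motion and use $1\le\langle q\rangle\omega$. For $0\le n\le2$ this yields
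$$|\partial_q^n(P(t)-q)|+|\partial_q^n(W-q)|\lesssim\langle q\rangle^{3-n}\int_s^t\omega^2g\,d\tau+\frac{\mathbf 1_{n=0}}{t-s}\int_s^t|A(\tau,X)|\,d\tau. \tag{5.7}$$
Also $|\partial_qP(t)|\lesssim1$. Hence $T_1+T_4$ accounts for the last term of (5.6), and for the first two terms with $\Theta$ replaced by $m(P(t))\mathcal Z\mu$.

*Times before $s$.* The rest of $\Theta$ is $m(P(t))\mathcal Z(\mathcal F-\mu)$, where
$$\mathcal F(s,y,q)-\mu(q)=f_0(X(0),P(0))+\int_0^s\mathcal G\,d\tau,\qquad \mathcal G=(\nabla_xh\cdot\nabla\mu)(\tau,X,P).$$
By Lemma 6(b,c,d), the term with $f_0$ contributes $T_5$. The same lemma gives
$$|\partial_q^n\mathcal G|\lesssim\langle q\rangle^{-3-\alpha}\omega^ng\quad(n\le2),\qquad |\partial_y\partial_q^n\mathcal G|\lesssim\langle q\rangle^{-3-\alpha}\lambda^{-1}\omega^ng\quad(n\le1).$$
Therefore
$$\langle q\rangle^\delta\big|\partial_q^n[m(P(t))\mathcal Z\mathcal G]\big|\lesssim\mathsf w\,\omega^{n-1}\mathcal Y\qquad(n=0,1). \tag{5.8}$$
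The case $n=1$ shows that the contribution of $\int_0^s\mathcal G$ to $|\nabla(\Theta-\Theta_0)|$ is covered by $T_1$.

It remains to bound its contribution to $|\Theta||\nabla^2W|$. For $\int_0^{s'}\mathcal G$, use (5.8) with $n=0$, together with $\omega^{-1}\le\lambda/r$ and Lemma 6(c). This gives $T_3$.

For $\int_{s'}^s\mathcal G\,d\tau=\mu(P(s'))-\mu(q)$, Lemma 6(b,d) gives
$$|\mathcal Z(\mu(P(s'))-\mu(q))|\lesssim\langle q\rangle^{-4-\alpha}\big(u\langle q\rangle+u'/\langle s\rangle\big).$$
Multiply by $|m(P(t))|$ and by the bound (5.7) for $\nabla^2W$. Since $\omega\le2\langle\tau\rangle/\lambda$ for $\tau\ge s$, this gives $T_2$. The claim follows.

**Step 4: integration.** We list bounds for $\iint T_i\,dq\,dy$, omitting the common factor $\varepsilon L^\delta\lambda(s)^a$.

* By (5.5) and (1.2), $T_1$ gives $\lambda(t)^{\sigma+a}\int_0^tr^{-1+2\delta}\langle\tau\rangle^{-1}d\tau\lesssim\lambda(t)^{\sigma+a}\langle s\rangle^{-1+3\delta}$.
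* In the same way, $T_2$ gives $\lambda(t)^{\sigma+a}\langle t\rangle^{2\delta}\langle s\rangle^{-1}$.
* In $T_3$ we have $r\sim\langle s\rangle$ and $\lambda^{a-1}\le1$. It gives $\lambda(t)^{2\sigma+\delta}\langle s\rangle^{-1+2\delta}$.
* By (5.4) with $b=3$, $T_4$ gives $\lambda(s)^{a-2+\delta}\le\lambda(t)^{\sigma+a}\langle s\rangle^{-1+\delta}$.

For $T_5$, Lemma 6(a) implies $\langle y/\langle s\rangle\rangle\lesssim\langle X(0)\rangle\langle q\rangle$, and hence
$$\int\langle X(0)\rangle^{-8}\langle q\rangle^{-8}dq\lesssim\langle s\rangle^{-3}\langle y/\langle s\rangle\rangle^{-4}.$$
Integrate in $y$ using (5.2), with $b=\delta$ for $u$ and $b=1+\delta$ for $u'$. Thus $T_5$ gives $(\langle s\rangle+\lambda(t)^{2\sigma+\delta})\langle s\rangle^{-2+\delta}$.

Since $2\sigma+\delta\le\sigma+a$, this proves (5.3). ∎

Now let $m$ be a polynomial of degree at most $2$. Write $m=\sum_Vm_V$, using a smooth dyadic partition with $m_V$ supported in $\langle p\rangle\sim V$. The next estimate is crude, but it decays rapidly in $K$.

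**Lemma 8.** *Let $U$ and $U^\sharp$ be $J$-limited, and let $U^\sharp$ be $L$-normalized. For $n\le M_0-2$,*
$$K\|\Pi_K\,d\Sigma_{m_V}[U]U^\sharp(t)\|_1\lesssim_nV^6\langle t\rangle^3J(1+L^{-1})\Big(\frac J{\lambda(t)K}\Big)^n.$$

*Proof.* Label trajectories by their data $(y,q)$ at time $0$. The derivative of $\int m_V\mathcal F\,dp$ is the push-forward $X(t)_*\Psi$ of the density
$$\Psi(y,q)=m_V(P(t))\int_0^t\Big(\nabla_y[h^\sharp(s,X,P)]\cdot\nabla_qF_0-\nabla_q[h^\sharp(s,X,P)]\cdot\nabla_yF_0\Big)ds.$$
Here we used that the flow preserves Poisson brackets.

By Lemma 6(e), each further derivative costs $\Lambda$, since $L\langle s\rangle\lesssim\Lambda$ whenever $U^\sharp(s)\ne0$. Liouville's theorem then gives
$$\|\partial_{y,q}^j\Psi\|_1\lesssim\Lambda^jV^6\langle t\rangle^3(1+L^{-1}).$$
With $\Gamma=\partial_y+\partial_q$, integration by parts gives
$$\nabla_xX(t)_*\Psi=X(t)_*\Big(\Gamma\cdot\big((\Gamma X(t))^{-1}\Psi\big)\Big).$$
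By Lemma 6(e) again, each $x$-derivative costs $\Lambda/\langle t\rangle=J/\lambda(t)$. Take $n+1$ derivatives. The term $\mathcal L_{m_V}[U^\sharp]$ is the special case $U=0$, $f_0=0$. ∎

**Proposition 9.** *For a polynomial $m$ of degree at most $2$,*
$$[\Sigma_{m_V}[U](t)]_t\lesssim V^{-\delta/2}(\varepsilon_0+\varepsilon^{3/2})\,\mathsf n(t),\qquad [\mathcal L_{m_V}[(0,\nabla|A|^2)](t)]_t\lesssim V^{-\delta}\varepsilon^2\,\mathsf n(t).$$
*If $\deg m\le1$, then also $[\mathcal L_{m_V}[U](t)]_t\lesssim V^{-\delta}\varepsilon\lambda(t)^a$.*

*Proof.* We have $\Sigma_{m_V}[0]=\int(m_Vf_0)(x-tp,p)\,dp$. Applying $\langle t\rangle\nabla_x$ to this integral amounts to applying $\Gamma$ to $m_Vf_0$. Hence $[\Sigma_{m_V}[0]]_t\lesssim\varepsilon_0V^{-1}\langle t\rangle^{-1}$.

Put $U^{J,L}(s)=U_L(s)$ if $J$ is the least dyadic number $\ge\max(1,L\lambda(s))$, and $U^{J,L}(s)=0$ otherwise. Let $U^J=\sum_LU^{J,L}$ and $U^{<J}=\sum_{J'<J}U^{J'}$. These series converge uniformly in $C^1_x$. Therefore, pointwise and boundedly,
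$$\Sigma_{m_V}[U]-\Sigma_{m_V}[0]=\sum_J\sum_L\int_0^1d\Sigma_{m_V}[U^{<J}+\varsigma U^J]\,U^{J,L}\,d\varsigma. \tag{5.9}$$
The pair in brackets is $J$-limited and has norm $O(\varepsilon)$. By (3.2), $U^{J,L}$ is $C\varepsilon J^{-10}\langle L\rangle^{-1}$ times an $L$-normalized pair. Only terms with $J\le2\lambda\langle L\rangle$ occur, where $\lambda=\lambda(t)$.

For a normalized pair, let $T$ be the left side in Lemma 8. Proposition 7, applied to $V^\delta m_V$, gives
$$T\lesssim T_0:=\varepsilon V^{-\delta}(KL)^\delta\langle t\rangle^{-1+7\delta}\lambda^{4\sigma}.$$
We also have
$$T\lesssim T_0\,\varepsilon^{-1}(V\langle t\rangle J)^7\max(1,L^{-2})\langle\lambda K/J\rangle^{-n}.$$
This follows from Lemma 8 if $\lambda K\ge J$, and from the previous bound otherwise.

Take the geometric mean of the two bounds, with weight $\delta/28$ on the second. Choose $n\ge308/\delta$, which fixes $M_0$. We use the inequalities
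$$K^\delta\le J^\delta\langle\lambda K/J\rangle,\qquad J\langle\lambda K/J\rangle\ge\langle\lambda K\rangle,\qquad J^{5\delta/4}\lesssim J^{-\delta}(\langle t\rangle\langle L\rangle)^{9\delta/4}.$$
They show that the $(J,L)$ term of (5.9) has $[\cdot]_t$ norm
$$\lesssim\varepsilon^{3/2}V^{-\delta/2}J^{-\delta}\min(L^{\delta/2},L^{-1/2})\,\mathsf n(t).$$
This is summable in $J$ and $L$, which proves the first claim.

Each of the linear responses in the statement is a sum of terms
$$\int_0^t\!\!\int w(s,x-(t-s)p)\,\theta(p)\,dp\,ds.$$
Here $w$ is a component of $\nabla A$, $B$ or $\nabla|A|^2$, and $\theta\in C_c^\infty$ satisfies $|\nabla^j\theta|\lesssim V^{-\delta}\langle p\rangle^{-2-\alpha+\delta-j}$. By (5.1) and smoothness, $\|\Pi_\kappa\nabla\theta\|_1\lesssim V^{-\delta}\min(\kappa^\delta,\kappa^{-11})$.

Put $r=t-s$. Since $\langle\lambda(t)K\rangle\le\langle\lambda(s)K\rangle\langle Kr\rangle$, the $[\cdot]_t$ norm of such a term is at most
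$$CV^{-\delta}\sup_K\int_0^t\frac{\min((Kr)^\delta,(Kr)^{-1})}{r}\,\sup_L\big(\langle\lambda(s)L\rangle^{10}\|w_L(s)\|_1\big)\,ds.$$
The kernel is integrable uniformly in $K$ and is at most $1/r$. For $\nabla A$ and $B$, the inner supremum is $O(\varepsilon\lambda(t)^a)$. For $\nabla|A|^2$, it is $O(\varepsilon^2\langle s\rangle^{-1}\lambda(t)^{\sigma+2a})$ by (3.1) and (1.2). Splitting at $s=t/2$ in the latter case gives the remaining claims. ∎

By (3.1), the series over $V$ in Proposition 9 converge uniformly and in $L^2$. We use them to define $\Sigma_m$ and $\mathcal L_m$ for polynomial $m$.

## 6. Proof of Theorem 1

### The map on sources

Given $\mathcal N$ satisfying (3.4), define $E,A,R$ and $U=(A,B)$ as in Section 3. Let $F=\mu+f$ solve the Vlasov equation with the given force $E$ and data $F_0$.

Since $A$ is a gradient, $P=\dot X-A(t,X)$ satisfies, along the characteristics,
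$$\dot P=E-\partial_tA-(P+A)\cdot\nabla A=-\nabla_xh.$$
As $A(0)=0$, it follows that $F(t,x,p+A)=\mathcal F[U](t,x,p)$.

Put $\rho=\int f\,dv=\int(\mathcal F-\mu)\,dp$ and $\mathcal J=\int p(\mathcal F-\mu)\,dp$. By Lemma 4 and Proposition 9,
$$[E]_t+[A]_t+[\rho]_t+[\mathcal J]_t\lesssim\varepsilon\lambda^a.$$
By (3.1) and (1.2), any product of two or three of these functions has $[\cdot]_t$ norm $O(\varepsilon^2\mathsf n(t))$.

Let $f_1=-\int_0^tE(s,x-(t-s)v)\cdot\nabla\mu(v)\,ds$ and $f_2=f-f_1$. For $m\in C_c^\infty$, the identity $E=\partial_tA+R$ gives
$$\int mf_1\,dv=\int A\cdot\nabla m\;\mu\,dp+\mathcal L_m[(A,-R)].$$
Consequently
$$\begin{aligned}\int mf_2\,dv={}&\Sigma_m[U]+\mathcal L_m[(0,\tfrac12\nabla|A|^2)]+\int\big(m(p+A)-m(p)\big)(\mathcal F-\mu)\,dp\\&+\int\big(m(p+A)-m(p)-A\cdot\nabla m(p)\big)\mu\,dp.\end{aligned}$$
Apply this to the partial sums of $\sum_Vm_V$, for $m=1$, $v$ and $v\otimes v$. By Proposition 9 and dominated convergence, the limits exist. Writing $\Sigma'_m$ for the sum of the first two terms, they are
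$$S_0=\Sigma_1',\qquad S_1=\Sigma'_p+A\rho,\qquad S_2=\Sigma'_{p\otimes p}+A\otimes\mathcal J+\mathcal J\otimes A+(1+\rho)A\otimes A.$$
Define the new source
$$\mathcal N'=\mathbb Q\operatorname{div}\big(S_2-E\otimes E+\tfrac12|E|^2\mathrm{Id}\big)-2|\nabla|\mathbb QS_1-\nabla S_0.$$
The estimates above give
$$\|\mathcal N'_K(t)\|_1\le C_0(\varepsilon_0+\varepsilon^{3/2})\,\mathsf n(t)\langle\lambda K\rangle^{-10}, \tag{6.1}$$
with $C_0\ge1$ independent of $\varepsilon$ and $\varepsilon_0$. Take $\varepsilon=2C_0\varepsilon_0$, with $\varepsilon_0$ small. By (1.2), $\mathcal N'$ again satisfies (3.4).

### The fixed point

The real gradient fields satisfying (3.4) form a bounded closed convex subset of $L^2(e^{-t}dt\,dx)$. This set is compact and metrizable in the weak topology.

Suppose that $\mathcal N_n\rightharpoonup\mathcal N$ in this set. The dyadic kernels lie in $L^2([0,t]\times\mathbb R^3)$, and the dyadic sums converge uniformly in $n$. So the fields and their first two $x$-derivatives converge pointwise and boundedly. Hence the trajectories and the functions $\mathcal F_n$ converge pointwise.

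The tails in $V$ are uniformly small, so $S_0,S_1,S_2$ converge pointwise. They and $E\otimes E$ are bounded in $L^2$, so they converge weakly. Thus $\mathcal N_n'\rightharpoonup\mathcal N'$. The Schauder–Tychonoff theorem gives a fixed point $\mathcal N=\mathcal N'$.

### The Poisson equation

We have $(\partial_t+v\cdot\nabla_x)f_2=-E\cdot\nabla_vf$ and $f_2(0)=f_0$. Testing against the truncated weights and passing to the limit gives
$$\partial_tS_0+\operatorname{div}S_1=0,\qquad \partial_tS_1+\operatorname{div}S_2=\rho E.$$
Let $\varrho=\rho-\operatorname{div}E$. Since $E$ is a gradient, $\operatorname{div}(E\otimes E-\frac12|E|^2\mathrm{Id})=E\operatorname{div}E$. Therefore
$$(\zeta+|k|)^2\tilde S_0=ik\cdot\Big(\tilde{\mathcal N}+(\zeta+2|k|)\hat E_0-\hat j_0-\widetilde{\varrho E}\Big)=ik\cdot\big(\mathcal P\tilde E-\widetilde{\varrho E}\big),$$
where the last equality is (3.5).

The transform of $\int f_1\,dv$ is $-\mathcal K\,ik\cdot\tilde E$. Hence
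$$\tilde\varrho=\tilde S_0-(1+\mathcal K)\,ik\cdot\tilde E=-\frac{ik\cdot\widetilde{\varrho E}}{(\zeta+|k|)^2}.$$
Since $t|k|e^{-t|k|}\le1$, this implies $\|\varrho(t)\|_2\le\int_0^t\|E\|_\infty\|\varrho\|_2\,ds$. So $\varrho=0$, and $F$ solves (1.1).

### Decay

Proposition 3 gives
$$\|E_{\rm L}\|_\infty\lesssim\varepsilon_0\ell^C\sum_{K\le1}K^2\langle K^2t\rangle^{-3/2}\langle\lambda K\rangle^{-10}+\varepsilon_0\langle t\rangle^{-2}\lesssim\varepsilon_0\ell^C\min(\lambda^{-2},\langle t\rangle^{-1}).$$
Using (6.1) in place of (3.4), it also gives
$$\begin{aligned}\|E-E_{\rm L}\|_\infty&\lesssim\varepsilon_0\ell^C\langle t\rangle^{10\delta}\lambda^{4\sigma}\sum_KK^3\langle\lambda K\rangle^{-10}\min\Big(1,\frac1{K^2\langle t\rangle}\Big)\\&\lesssim\varepsilon_0\langle t\rangle^{11\delta}\lambda^{4\sigma-1}\min(\lambda^{-2},\langle t\rangle^{-1}).\end{aligned}$$
Since $\min(\lambda^{-2},\langle t\rangle^{-1})=\langle t\rangle^{-\beta}$, this proves (i).

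### Scattering

Lemma 6(b,d) gives
$$|\nabla_x\mathcal F|+\langle t\rangle^{-1}|\nabla_p\mathcal F|\lesssim\langle p\rangle^{-4-\alpha}. \tag{6.2}$$
Thus, with all functions evaluated at $(t,x+tv,v)$,
$$\Big|\frac d{dt}\mathcal F\Big|\lesssim\big(\langle t\rangle|\nabla_xh|+|A|\big)\langle v\rangle^{-4-\alpha},\qquad |F-\mathcal F|\lesssim\langle t\rangle|A|\langle v\rangle^{-4-\alpha}. \tag{6.3}$$
For $t\ge1$, integrate in $v$ using (5.2) and (3.2), with $b=\delta$ for $\nabla A$ and $B$, and $b=1+\delta$ for $A$. Uniformly in $x$, the two integrals are $O(\varepsilon t^{-2+\delta}\lambda^a)$ and $O(\varepsilon t^{-1+\delta}\lambda^a)$. This proves the first part of (ii).

Straight lines are almost straight, so (3.3) gives
$$\int_{I_t}\big(\langle\tau\rangle|\nabla_xh|+|A|\big)\,d\tau+\langle t\rangle\|A(t)\|_\infty\lesssim\varepsilon\langle t\rangle\lambda^{-2+\delta}.$$
If $\alpha<2$, this is summable over dyadic times. With (6.3), it proves the second part of (ii).

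### Uniqueness

Put $w=\langle v\rangle^{(5+\alpha)/2}$. Our solution lies in the class of (iii), by Duhamel's formula, because $E\in L^\infty_{t,\rm loc}L^2$ and $w\nabla\mu\in L^2$.

Let $(F',E')$ be another solution in this class, and put $g=F'-F$. Then
$$(\partial_t+v\cdot\nabla_x+E'\cdot\nabla_v)g=-(E'-E)\cdot\nabla_vF,\qquad \partial_t(E'-E)=-\mathbb Q\int vg\,dv.$$
By (6.2), $w\nabla_vF\in L^\infty_xL^2_v$, locally uniformly in time. Also $\|\int vg\,dv\|_2\lesssim\|wg\|_2$. Gronwall's inequality for $\|wg\|_2+\|E'-E\|_2$ gives $g=0$. ∎

## References

1. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping in finite regularity for unconfined systems with screened interactions*, Comm. Pure Appl. Math. 71 (2018).
2. J. Bedrossian, N. Masmoudi, C. Mouhot, *Linearized wave-damping structure of Vlasov–Poisson in ℝ³*, arXiv:2007.08580.
3. D. Han-Kwan, T. T. Nguyen, F. Rousset, *On the linearized Vlasov–Poisson system on the whole space around stable homogeneous equilibria*, Comm. Math. Phys. 387 (2021).
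4. D. Han-Kwan, T. T. Nguyen, F. Rousset, *Asymptotic stability of equilibria for screened Vlasov–Poisson systems via pointwise dispersive estimates*, Ann. PDE 7 (2021).
5. A. D. Ionescu, Q.-H. Nguyen, *Nonlinear Landau damping for the unconfined Vlasov–Poisson system in 2D*, arXiv:2609.28251.
6. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *On the stability of homogeneous equilibria in the Vlasov–Poisson system on ℝ³*, Class. Quantum Grav. 40 (2023); arXiv:2305.11166.
7. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping for the Vlasov–Poisson system in ℝ³: the Poisson equilibrium*, Ann. PDE 10 (2024).
8. H. Li, Q.-H. Nguyen, Z. Xue, *Pointwise wave–damping for linearized Vlasov–Poisson: compactly supported radial equilibria and relativistic applications*, arXiv:2610.26600.
9. Y. Meyer, *Remarques sur un théorème de J.-M. Bony*, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981).
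10. C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).
11. Q.-H. Nguyen, D. Wei, Z. Zhang, *A new proof of nonlinear Landau damping for the 3D Vlasov–Poisson system near Poisson equilibrium*, Acta Math. Sci. 45 (2025).
12. T. T. Nguyen, *Landau damping and survival threshold*, arXiv:2305.08672.
13. T. T. Nguyen, *Landau damping below survival threshold*, arXiv:2412.18620.
14. O. Penrose, *Electrostatic instabilities of a uniform non-Maxwellian plasma*, Phys. Fluids 3 (1960).
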